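\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Lat}{\mathcal L}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}

\title{A deletion--contraction proof of the weighted inequality\\ for matroid flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the weighted inequality of Dong, Liu, and Mao for the flats of an arbitrary loopless matroid.
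The proof applies deletion and contraction to one explicit quadratic form, and it needs no Chow rings, Lorentzian polynomials, eigenvalues, or limits.
The sharp points--lines--planes inequality, the log-concavity of the characteristic polynomial, and Brylawski's strengthening of the latter thereby receive elementary proofs.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $M$ be a matroid on a finite set $E$, with rank function $\rk$, closure operator $\cl$, and rank $r=\rk(E)$.
A \emph{flat} is a set equal to its own closure.
We write $\Lat(M)$ for the lattice of flats and $\F_i(M)$ for the set of flats of rank $i$.
The numbers $W_i(M)=|\F_i(M)|$ are the \emph{Whitney numbers of the second kind}; for $i=1,2,3$ they count the \emph{points}, \emph{lines}, and \emph{planes} of $M$.
Our notation for restriction, deletion, and contraction is that of~\cite{Oxley11}.

Mason~\cite{Mason72} expected the numbers $W_i(M)$ to be log-concave in $i$.
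This is false~\cite{Larson26}, and even unimodality can fail~\cite{DLLW26}.
At $i=2$, his \emph{points--lines--planes conjecture} predicts in its sharp form that
\begin{equation}\label{eq:plp}
	W_2(M)^2\ge\frac{3\,(W_1(M)-1)}{2\,(W_1(M)-2)}\,W_1(M)\,W_3(M)
	\quad\text{when }r\ge3.
\end{equation}
The graphic case is due to Stonesifer~\cite{Stonesifer75}, and the case with at most four points on a line to Seymour~\cite{Seymour82}.

Now let $M$ be loopless with $r\ge1$, and let $\mu$ be the M\"obius function of $\Lat(M)$.
The \emph{Whitney numbers of the first kind} $w_i(M)$ and their reduced versions $\nu_i(M)$ are read off from the \emph{characteristic polynomial}:
\[
\chi_M(t)=\sum_{K\in\Lat(M)}\mu(\varnothing,K)\,t^{r-\rk(K)}
=\sum_{i=0}^{r}(-1)^iw_i(M)\,t^{r-i}
=(t-1)\sum_{i=0}^{r-1}(-1)^i\nu_i(M)\,t^{r-1-i}.
\]
With the convention $\nu_{-1}(M)=\nu_r(M)=0$, this says that
\begin{equation}\label{eq:w-nu}
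	w_i(M)=\nu_{i-1}(M)+\nu_i(M)\quad\text{for all }0\le i\le r.
\end{equation}
The Heron--Rota--Welsh conjecture~\cite{Her72,Rota71,Welsh76} states that the $w_i(M)$ are log-concave.
After work of Huh~\cite{Huh12} and of Huh and Katz~\cite{HK12} on representable matroids, it was settled by Adiprasito, Huh, and Katz~\cite{AHK18}.
Brylawski~\cite{Brylawski82} had asked for more, namely that
\begin{equation}\label{eq:ulc}
	\frac{w_i(M)^2}{\binom ni^2}\ge
	\frac{w_{i-1}(M)}{\binom n{i-1}}\,\frac{w_{i+1}(M)}{\binom n{i+1}}
	\quad\text{for all }1\le i\le r-1,\text{ where }n=|E|.
\end{equation}

Dong, Liu, and Mao~\cite{DLM26} recently derived both~\eqref{eq:plp} and~\eqref{eq:ulc} from the following theorem.
Our purpose is to give it an elementary proof.

\begin{theorem}[{\cite[Theorem~1.4]{DLM26}}]\label{thm:main}
	For every loopless matroid $M$ of rank $r$, every $1\le i\le r-1$, and all real numbers $(a_F)_{F\in\F_i(M)}$,
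	\begin{equation}\label{eq:main}
		\sum_{H\in\F_{i+1}(M)}
		\frac{\bigl(\sum_{F\in\F_i(M|H)}a_F\bigr)^2}{\nu_{i-1}(M|H)}
		\le
		\frac{\bigl(\sum_{F\in\F_i(M)}a_F\bigr)^2}{\nu_{i-1}(M)}
		+\sum_{F\in\F_i(M)}\frac{|\F_1(M/F)|-1}{\nu_{i-1}(M|F)}\,a_F^2.
	\end{equation}
\end{theorem}

Its two main consequences then become elementary as well.

\begin{theorem}[{\cite[Theorem~1.5]{DLM26}}]\label{thm:plp}
	Every matroid of rank at least $3$ satisfies~\eqref{eq:plp}.
	The bound is attained precisely when no plane has more than three points.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.7]{DLM26}}]\label{thm:ulc}
	Every loopless matroid satisfies~\eqref{eq:ulc}.
	For a given $i$, the bound is attained precisely when there is no circuit of size at most $i+2$.
\end{theorem}

The proof of Theorem~\ref{thm:main} in~\cite{DLM26} rests on the degree-one Hodge--Riemann relations for the Chow ring of a matroid~\cite{AHK18}.
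These relations have since been approached in several ways~\cite{AP23,BES,BHMPW22,BL21,Hsiao25,Perm26}.
The most economical proof we know is that of Br\"and\'en and Leake~\cite{BL21}.
It builds a volume polynomial for each interval of $\Lat(M)$ and shows, with the Perron--Frobenius theorem, that this polynomial is Lorentzian on the cone of strictly submodular functions.
To reach~\eqref{eq:main}, one must still pass to the boundary of that cone and compute intersection numbers.

We work instead with one quadratic form $Q$ and one linear form $\ell$ on the flats of ranks $i$ and $i+1$, and show that $Q\le0$ on $\ker\ell$.
Deleting and contracting an element gives $\ell=\ell'+\ell''$ and $Q\le Q'+Q''$.
The only obstacle to induction is that $\ell(u)=0$ does not force $\ell'(u)=\ell''(u)=0$.
It disappears once we add to $u$ a suitable multiple of a function that $Q$ and $\ell$ ignore but $\ell''$ does not.

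Several ingredients have earlier sources.
The form $Q$ is the intersection form computed in~\cite[Section~3.2]{DLM26}, rewritten as a difference of sums of squares.
Its matrix is the \emph{tropical Laplacian} of a truncated Bergman fan, and Katz~\cite{Katz16} suggested proving log-concavity by determining its signature combinatorially.
The functions that we add to $u$ are the linear relations of the Chow ring, which also serve as normalizations in~\cite{BL21}.
Inductions that delete an element appear, for whole Chow rings, in~\cite{AP23,BHMPW22,Hsiao25}.
Splitting a Dirichlet form between a deletion and a contraction is the method of Jerrum and Son~\cite{JS02} for balanced matroids; see also~\cite{JSTV04}.
There the gap between the two resulting means is estimated using the balance hypothesis.
What appears to be new here is that, for M\"obius weights on flats, this gap can be made zero at no cost.

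Section~\ref{sec:proof} contains the whole proof of Theorem~\ref{thm:main}.
Section~\ref{sec:app}, which is not needed for it, deduces Theorems~\ref{thm:plp} and~\ref{thm:ulc} along the lines of~\cite{DLM26}.

\section{An elementary proof of the weighted inequality}\label{sec:proof}

Throughout this section $M$ is loopless.
For flats $F$ and $H$, we write $F\lessdot H$ if $F\subset H$ and $\rk(H)=\rk(F)+1$.

\subsection{M\"obius weights}

The \emph{weight} of a flat $K$ is $m(K)=(-1)^{\rk(K)}\mu(\varnothing,K)$, so that $w_i(M)$ is the total weight of $\F_i(M)$.
We have the classical formula
\begin{equation}\label{eq:whitney}
	\mu(\varnothing,K)=\sum_{S\subseteq E:\ \cl(S)=K}(-1)^{|S|}.
\end{equation}
Indeed, summing the right side over all flats inside a flat $G$ gives $\sum_{S\subseteq G}(-1)^{|S|}$, which is $1$ for $G=\varnothing$ and $0$ otherwise.
The following lemma is also classical~\cite{Rota64,Weisner35}.

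\begin{lemma}[Weisner]\label{lem:weisner}
	If $H$ is a flat and $e\in H$, then
	\begin{equation}\label{eq:weisner}
		m(H)=\sum_{F\lessdot H,\ e\notin F}m(F).
	\end{equation}
	In particular, every flat has positive weight.
\end{lemma}

\begin{proof}
	In~\eqref{eq:whitney} for $K=H$, the term of each $S$ with $e\notin S$ cancels that of $S\cup e$.
	The surviving terms come from the sets $S\cup e$ for which $\cl(S)\lessdot H$ and $e\notin\cl(S)$.
	Grouping them by $F=\cl(S)$ gives~\eqref{eq:weisner}.
	The sum in~\eqref{eq:weisner} is nonempty, because $e$ lies in a basis of $H$.
	Positivity therefore follows from $m(\varnothing)=1$ by induction on the rank.
\end{proof}

\subsection{The quadratic form}

Let $0\le i\le r$.
In the sums below, $F$ runs over $\F_i(M)$ and $H$ over $\F_{i+1}(M)$; the latter set is empty if $i=r$.
For a function $u:\Lat(M)\to\R$, define
\begin{align*}
	\ell_{M,i}(u)&=\sum_F m(F)\,u(F),\\
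	Q_{M,i}(u)&=\sum_F m(F)\,u(F)^2+\sum_H m(H)\,u(H)^2
	-\sum_{F\lessdot H}m(F)\bigl(u(H)-u(F)\bigr)^2.
\end{align*}
We abbreviate these to $\ell$ and $Q$, and let $B$ be the symmetric bilinear form with $B(u,u)=Q(u)$.
For $e\in E$, let $\alpha_e$ be the indicator function of the flats that contain $e$.

\begin{lemma}\label{lem:alpha}
	For every $e\in E$ and every $u$, we have $B(u,\alpha_e)=\ell(u)$ and $\ell(\alpha_e)=\nu_{i-1}(M)$.
\end{lemma}

\begin{proof}
	By definition,
	\[
	B(u,\alpha_e)=\sum_{F\ni e}m(F)\,u(F)+\sum_{H\ni e}m(H)\,u(H)
	-\sum_{F\lessdot H,\ e\in H\setminus F}m(F)\bigl(u(H)-u(F)\bigr).
	\]
	The terms in $u(H)$ cancel by~\eqref{eq:weisner}.
	Each $F$ with $e\notin F$ occurs exactly once in the last sum, with $H=\cl(F\cup e)$.
	What remains is thus $\ell(u)$.
	Taking $u=1$ gives $\ell_{M,i}(\alpha_e)+\ell_{M,i+1}(\alpha_e)=w_i(M)$ for $i<r$.
	Since $\ell_{M,0}(\alpha_e)=0$, the second assertion follows from~\eqref{eq:w-nu} by induction on $i$.
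\end{proof}

By Lemmas~\ref{lem:weisner} and~\ref{lem:alpha}, $\nu_{i-1}(M)>0$ for $1\le i\le r$.
Moreover, Lemma~\ref{lem:alpha} shows that
\begin{equation}\label{eq:invariance}
	\text{adding a multiple of }\alpha_e-\alpha_f\text{ to }u\text{ changes neither }\ell(u)\text{ nor }Q(u).
\end{equation}

\subsection{Deletion and contraction}

Suppose that $M$ is simple and $e\in E$, so that $M\setminus e$ and $M/e$ are loopless.
Consider the injections
\[
\Lat(M\setminus e)\longrightarrow\Lat(M),\quad G\longmapsto\cl(G),
\qquad\qquad
\Lat(M/e)\longrightarrow\Lat(M),\quad G\longmapsto G\cup e.
\]
Both preserve inclusion; the first preserves rank, and the second raises it by one.
We use them to regard the two smaller lattices as subsets of $\Lat(M)$, which may overlap.
A function on $\Lat(M)$ is then also a function on each of them.
For $1\le i\le r-1$, set
\[
\ell'=\ell_{M\setminus e,\,i},\qquad Q'=Q_{M\setminus e,\,i},\qquad
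\ell''=\ell_{M/e,\,i-1},\qquad Q''=Q_{M/e,\,i-1}.
\]
These forms are defined because both minors have rank at least $r-1$.

\begin{lemma}\label{lem:dc}
	For every $u:\Lat(M)\to\R$, we have $\ell(u)=\ell'(u)+\ell''(u)$ and $Q(u)\le Q'(u)+Q''(u)$.
\end{lemma}

\begin{proof}
	Let $m'$ and $m''$ be the weights of $M\setminus e$ and $M/e$, extended by zero to $\Lat(M)$.
	For $S\subseteq E\setminus e$, our injections send the closures of $S$ in these minors to $\cl(S)$ and $\cl(S\cup e)$, respectively.
	Splitting~\eqref{eq:whitney} into the sets that avoid $e$ and the sets that contain $e$ therefore gives
	\[
	m=m'+m''.
	\]
	This proves the first assertion.
	It also shows that the first two sums in $Q$ are the totals of the corresponding sums in $Q'$ and $Q''$.

	Every pair in the last sum of $Q'$ or $Q''$ is one of the pairs $F\lessdot H$ of $M$.
	For each such pair of $M$, the square $(u(H)-u(F))^2$ is subtracted with coefficient $m'(F)+m''(F)$ in $Q$, with coefficient $m'(F)$ or $0$ in $Q'$, and with coefficient $m''(F)$ or $0$ in $Q''$.
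	The inequality follows because $m'$ and $m''$ are nonnegative.
\end{proof}

\begin{proposition}\label{prop:key}
	Let $M$ be loopless of rank $r$, and let $0\le i\le r$.
	If $\ell_{M,i}(u)=0$, then $Q_{M,i}(u)\le0$.
\end{proposition}

\begin{proof}
	We use induction on $|E|$.
	If $i=r$, then $u(E)=0$ and $Q(u)=0$.
	If $i=0$, then $u(\varnothing)=0$, and $Q(u)=0$ because $\varnothing$ and all points have weight $1$.
	So let $1\le i\le r-1$.
	The statement depends only on $\Lat(M)$, so we may assume that $M$ is simple.

	Choose $F_0\in\F_i(M)$ and elements $e\in F_0$ and $f\in E\setminus F_0$.
	Delete and contract $e$.
	Then
	\[
	\ell''(\alpha_e-\alpha_f)=\sum_{F:\ e\in F,\ f\notin F}m''(F)\ge m''(F_0)>0.
	\]
	Hence there is $t\in\R$ such that $v=u+t(\alpha_e-\alpha_f)$ satisfies $\ell''(v)=0$.
	By~\eqref{eq:invariance}, $\ell(v)=0$ and $Q(v)=Q(u)$.
	Lemma~\ref{lem:dc} now gives $\ell'(v)=0$, so the induction hypothesis applies to $v$ in both minors.
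	Therefore
	\[
	Q(u)=Q(v)\le Q'(v)+Q''(v)\le0.\qedhere
	\]
\end{proof}

\subsection{Proof of the weighted inequality}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Let $u$ be any function on $\Lat(M)$, fix $e\in E$, and put $c=\ell(u)/\nu_{i-1}(M)$.
	By Lemma~\ref{lem:alpha}, we have $\ell(u-c\alpha_e)=0$ and $Q(u-c\alpha_e)=Q(u)-\ell(u)^2/\nu_{i-1}(M)$.
	Proposition~\ref{prop:key} thus yields
	\begin{equation}\label{eq:index}
		Q(u)\le\frac{\ell(u)^2}{\nu_{i-1}(M)}.
	\end{equation}

	Restricting to a flat does not change the weights below it.
	So~\eqref{eq:w-nu}, applied to $M|F$ and $M|H$, gives
	\[
	m(F)=\nu_{i-1}(M|F),\qquad
	\sum_{F:\,F\lessdot H}m(F)-m(H)=w_i(M|H)-\nu_i(M|H)=\nu_{i-1}(M|H).
	\]
	Each $F$ is covered by exactly $|\F_1(M/F)|$ flats.
	Expanding the squares in $Q$, we get
	\[
	Q(u)=\sum_H\Bigl(2u(H)\sum_{F:\,F\lessdot H}m(F)\,u(F)-\nu_{i-1}(M|H)\,u(H)^2\Bigr)
	-\sum_F\bigl(|\F_1(M/F)|-1\bigr)\,m(F)\,u(F)^2.
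	\]
	Now choose
	\[
	u(F)=\frac{a_F}{\nu_{i-1}(M|F)},\qquad
	u(H)=\frac{\sum_{F\in\F_i(M|H)}a_F}{\nu_{i-1}(M|H)}.
	\]
	Then $\ell(u)=\sum_Fa_F$, and $Q(u)$ is the left side of~\eqref{eq:main} minus the last sum in~\eqref{eq:main}.
	Hence~\eqref{eq:index} is exactly~\eqref{eq:main}.
\end{proof}

\section{Applications}\label{sec:app}

For the constant function $u=1$ and $1\le i\le r-1$, inequality~\eqref{eq:index} reads
\[
\nu_{i-1}(M)\bigl(w_i(M)+w_{i+1}(M)\bigr)\le w_i(M)^2.
\]
By~\eqref{eq:w-nu}, this is $\nu_{i-1}(M)\,\nu_{i+1}(M)\le\nu_i(M)^2$, the log-concavity theorem of~\cite{AHK18}.
The two deductions below are condensed from~\cite[Section~4]{DLM26}.

\subsection{The points--lines--planes conjecture}

We use the theorem of de Bruijn and Erd\H{o}s~\cite{dBE48} that a simple matroid of rank $3$ has at least as many lines as points.

\begin{proof}[Proof of Theorem~\ref{thm:plp}]
	We may assume that $M$ is simple; let $n=|E|=W_1(M)$.
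	Then $\nu_1(M|K)=|K|-1$ for every flat $K$ of rank at least $2$.
	For a flat $K$ of rank at least $3$, put
	\[
	\delta(K)=\frac{W_2(M|K)^2}{|K|-1}-\sum_{L\in\F_2(M|K)}\frac1{|L|-1}.
	\]
	A line $L$ lies in $|\F_1(M/L)|$ planes, so~\eqref{eq:main} with $i=2$ and all $a_L=1$ becomes
	\[
	\sum_{H\in\F_3(M)}\delta(H)\le\delta(E).
	\]

	Consider a plane $H$ with $h$ points and $b\ge h$ lines.
	If $h=3$, then $\delta(H)=3/2$.
	If $b>h$, then $\delta(H)\ge b(b-h+1)/(h-1)>2$.
	If $b=h\ge4$, then some line has at least three points, and $\delta(H)\ge h/(h-1)+1/2>3/2$.
	Next, $\sum_L(|L|-1)\le\sum_L\binom{|L|}2=\binom n2$, where $L$ runs over all lines of $M$.
	By Cauchy--Schwarz, $\sum_L1/(|L|-1)\ge W_2(M)^2/\binom n2$.
	Altogether,
	\[
	\frac32\,W_3(M)\le\delta(E)\le\frac{n-2}{n(n-1)}\,W_2(M)^2,
	\]
	which is~\eqref{eq:plp}.
	Equality forces $h=3$ for every plane.
	In that case $W_2(M)=\binom n2$ and $W_3(M)=\binom n3$, and equality does hold.
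\end{proof}

\subsection{Brylawski's conjecture}

Order $E$ linearly, and call a circuit minus its least element a \emph{broken circuit}.
For the equality case we use the theorem that $w_j(M)$ counts the $j$-subsets of $E$ containing no broken circuit~\cite{Brylawski77,Rota64}.

\begin{proof}[Proof of Theorem~\ref{thm:ulc}]
	Let $N$ be any loopless matroid, and let $1\le i\le\rk(N)-2$.
	If $H\in\F_{i+1}(N)$, then each $F\lessdot H$ misses some element of a fixed basis of $H$.
	Summing~\eqref{eq:weisner} over this basis gives $\sum_{F:\,F\lessdot H}m(F)\le(i+1)\,m(H)$.
	Apply~\eqref{eq:index} to $N$, with $u=1$ in rank $i$ and $u=1+1/i$ in rank $i+1$.
	We obtain
	\[
	w_i(N)+\frac{i+1}{i}\,w_{i+1}(N)\le Q_{N,i}(u)\le\frac{w_i(N)^2}{\nu_{i-1}(N)}.
	\]
	By~\eqref{eq:w-nu}, this rearranges to
	\begin{equation}\label{eq:monotone}
		(i+1)\Bigl(1+\frac{\nu_{i+1}(N)}{\nu_i(N)}\Bigr)\le i\Bigl(1+\frac{\nu_i(N)}{\nu_{i-1}(N)}\Bigr).
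	\end{equation}

	Let $N$ be $M$ with a coloop added.
	Then $\chi_N(t)=(t-1)\chi_M(t)$, so $\nu_j(N)=w_j(M)$.
	For $1\le j\le r$, put $s_j=n+1-j-j\,w_j(M)/w_{j-1}(M)$.
	Since $w_1(M)\le n$, inequality~\eqref{eq:monotone} gives $0\le s_1\le\dots\le s_r$.
	The numbers $p_j=w_j(M)/\binom nj$ satisfy
	\[
	\frac{p_j}{p_{j-1}}=1-\frac{s_j}{n+1-j}.
	\]
	Hence $p_{i+1}/p_i\le p_i/p_{i-1}$ for $1\le i\le r-1$, which is~\eqref{eq:ulc}.
	Equality holds exactly when $s_{i+1}=0$, that is, when $w_j(M)=\binom nj$ for all $j\le i+1$.
	This means that no broken circuit has size at most $i+1$, or equivalently that no circuit has size at most $i+2$.
\end{proof}

\begin{remark}
	As in~\cite[Section~4.3]{DLM26}, one may instead take $N$ to be the free coextension of $M$.
	Then $\nu_j(N)$ is the number of independent $j$-sets of $M$~\cite{Brylawski77}, and the same computation gives the strong Mason inequality, first proved in~\cite{ALGV24,BH20}.
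\end{remark}

\section*{Declaration of AI usage}
This paper, including its proofs, was written by an AI system.

\end{document}
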